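# Ulrich bundles exist for all sufficiently ample polarizations, and for all polarizations in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth projective variety, of any dimension and over any field, carries an Ulrich bundle for every sufficiently ample line bundle. We deduce that in positive characteristic every smooth projective variety carries an Ulrich bundle in every projective embedding. Thus the existence problem of Eisenbud, Schreyer and Weyman, recently answered negatively over ℂ, has a positive answer for smooth varieties in characteristic $p$. We also answer it positively for abelian and toric varieties in every characteristic. The results extend to singular varieties under the necessary hypothesis that a maximal Cohen–Macaulay sheaf exists.

## 1. Introduction

A *variety* is an integral projective scheme of dimension $n\ge1$ over a field $k$. A *polarization* is an ample, globally generated line bundle, for instance a very ample one. Powers of line bundles are tensor powers.

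A nonzero coherent sheaf $E$ on an $n$-dimensional projective scheme $X$ is *Ulrich* for a polarization $L$ if
$$H^i(X,E\otimes L^{-j})=0\qquad\text{for all } i \text{ and all } 1\le j\le n .$$
Eisenbud, Schreyer and Weyman [ESW, p. 543] asked whether every embedded variety carries an Ulrich sheaf. This is the geometric form of a question of Ulrich [Ul]. It is the central problem of the subject, and the study of the geometry of Ulrich bundles, such as their positivity [LS, LMS], depends on it for examples.

### Previous results

- Ulrich sheaves exist on curves and Veronese varieties [ESW], on complete intersections [HUB], on abelian surfaces [Be1], and on many other special varieties; see [Be2].
- Coskun and Huizenga [CH] proved that a smooth complex **surface** has Ulrich bundles for all large powers of an ample line bundle.
- Anghel [An1] constructed smooth embedded complex surfaces with no Ulrich bundle. Lopez [Lo] extended this to all higher dimensions. He suggested that the main remaining question is existence for sufficiently ample polarizations.
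- In characteristic $p$, Pine [Pi] proved that every smooth embedded **surface** has an Ulrich bundle. In arbitrary dimension only substitutes were known: lim Ulrich sequences [Ma, IMW] and weakly Ulrich bundles [Pi].

### New results

Call a nonzero coherent sheaf on a variety *maximal Cohen–Macaulay* (MCM) if it has depth $n$ at every closed point of its support. This condition is local and involves no polarization. Every Ulrich sheaf is MCM. If $X$ is smooth, or merely Cohen–Macaulay, then $\mathcal O_X$ is MCM.

**Theorem A.** *Let $X$ be a smooth or Cohen–Macaulay variety over any field. There is a line bundle $L_0$ such that, whenever $L\otimes L_0^{-1}$ is nef, $L$ is very ample and $(X,L)$ carries an Ulrich vector bundle. In particular, for every ample $H$, the pair $(X,H^m)$ carries an Ulrich bundle for all $m\gg0$.*

*The same holds, with Ulrich sheaves in place of bundles, for every variety that has an MCM sheaf.*

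**Theorem B.** *Let $k$ have characteristic $p>0$. Every smooth variety over $k$ carries an Ulrich bundle for every polarization. More generally, an arbitrary polarized variety $(X,L)$ over $k$ carries an Ulrich sheaf if and only if $X$ has an MCM sheaf.*

In characteristic zero we obtain a uniform bound.

**Theorem C.** *There is a constant $C'(n)$, depending only on $n$, with the following property. Let $X$ be a smooth $n$-dimensional variety in characteristic zero, $H$ a polarization, and $t\ge1$ an integer with $H^t\otimes\omega_X^{-1}$ ample. Then $(X,H^m)$ carries an Ulrich bundle for all $m\ge C'(n)\,t$.*

For Fano and Calabi–Yau varieties one can take $t=1$. Anghel's examples show that linear growth in $t$ is necessary already for surfaces (Remark 6.1).

**Theorem D.** *In any characteristic, every abelian variety carries an Ulrich bundle for every polarization. Every normal projective toric variety carries an Ulrich sheaf for every polarization, and this sheaf is a bundle if the variety is smooth.*

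Theorem B and the known consequences of Ulrich sheaves ([ESW, Theorem 0.3 and Proposition 2.1], [ES2, Theorem 4.2]) give the following.

**Corollary E.** *Let $X\subset\mathbb P^N$ be a Cohen–Macaulay variety over an algebraically closed field of characteristic $p>0$.*

1. *A power of the Chow form of $X$ is the determinant of a matrix of linear forms in the Plücker coordinates.*
2. *The cone of cohomology tables of coherent sheaves on $X$ equals that of $\mathbb P^n$.*
3. *The homogeneous coordinate ring of $X$ has a graded Ulrich module.*

We make no claim about minimal ranks. Nor do we decide whether every singular variety in characteristic $p$ has an MCM sheaf, which is a global form of the small Cohen–Macaulay conjecture.

### The method

On a finite cover of $X$ we construct an Ulrich sheaf as the kernel of a general map $\varphi:A\to B$ between two explicit sheaves. We need $\varphi$ to induce isomorphisms
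$$H^*(A\otimes L^{-j})\to H^*(B\otimes L^{-j}),\qquad j=1,\dots,n.$$
These are $n$ open conditions on the vector space $\operatorname{Hom}(A,B)$. So they can be checked **one at a time, with a different map for each $j$**.

Each condition reduces to the semistability of certain Kronecker modules. We prove this semistability by taking initial terms at the generic point, which turns it into an expansion inequality for subsets of a box.

Several ingredients come from earlier work. Line bundles of mixed sign on $(\mathbb P^1)^n$ were used by Eisenbud and Schreyer [ES1], and were combined with a Noether normalization in [Ma, IMW, Pi]. The link between Kronecker modules and the vanishing of cohomology appears in [AK]. The Frobenius step from Theorem A to Theorem B is the one Pine used for surfaces.

## 2. Preliminaries

Over an infinite field, every polarization $H$ is $\pi^*\mathcal O(1)$ for a finite surjective map $\pi:X\to\mathbb P^n$. By the Auslander–Buchsbaum formula, a nonzero coherent sheaf $M$ is MCM if and only if $\pi_*M$ is locally free.

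Put $M^D=\mathcal Hom(M,\omega_X)$, where $\omega_X$ is the dualizing sheaf. Finite duality gives
$$\pi_*(M^D)\cong(\pi_*M)^\vee(-n-1).\tag{2.1}$$

A sheaf $F$ is *$c$-regular* for $H$ if $H^i(F\otimes H^{c-i})=0$ for all $i>0$. By Mumford's theorem, a $c$-regular sheaf $F$ on $\mathbb P^n$ is $(c+1)$-regular, $F(c)$ is globally generated, and $\bigoplus_{t\ge c}H^0(F(t))$ is generated in degree $c$.

**Lemma 2.1.** *Let $D$ be a bounded complex of coherent sheaves on $\mathbb P^n$ with $R\Gamma(D(-j))=0$ for $1\le j\le n$. Then each cohomology sheaf of $D$ is a trivial bundle, possibly zero.*

*Proof.* The cone $D'$ of the evaluation map $R\Gamma(D)\otimes\mathcal O\to D$ satisfies $R\Gamma(D'(-j))=0$ for $0\le j\le n$. The sheaves $\mathcal O,\dots,\mathcal O(n)$ generate the derived category [Bei], so $D'=0$. ∎

In particular, Ulrich sheaves are MCM. They are therefore locally free on smooth varieties.

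**Lemma 2.2.** *Let $(X,L)$ be a polarized projective $k$-scheme of dimension $n$.*

*(a) Let $f:Y\to X$ be a finite morphism of $n$-dimensional projective schemes, not necessarily $k$-linear. If $E$ is Ulrich for $f^*L$, then $f_*E$ is Ulrich for $L$.*

*(b) If $X_\Omega$ has an Ulrich sheaf (respectively bundle) for some field extension $\Omega/k$, then so does $X$.*

*Proof.* Part (a) follows from the projection formula.

For (b), the given sheaf $E$ is defined over a finitely generated $k$-subalgebra $\Gamma\subset\Omega$. After inverting an element of $\Gamma$, the model is flat over $\Gamma$, and it is locally free if $E$ is. By semicontinuity we may also assume that all its fibres are Ulrich. A closed point of $\operatorname{Spec}\Gamma$ has residue field $k'$ finite over $k$. Push the corresponding fibre forward along the finite flat map $X_{k'}\to X$. ∎

A *Kronecker module* over a field $K$ is a linear map $R\otimes W\to W'$ of finite-dimensional vector spaces. We assume that $w=\dim W$ and $w'=\dim W'$ are positive. The module is *semistable* if
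$$\frac{\dim U'}{w'}\ge\frac{\dim U}{w}\qquad\text{for all subspaces } U\subset W,\ U'\subset W' \text{ with } RU\subset U'.$$

A direct sum of copies of a semistable module is semistable, as one sees by filtering by partial sums. It follows that semistability over $K$ implies semistability over $\overline K$. Indeed, a destabilizing pair would be defined over a finite extension $K'$. Viewed over $K$, it would destabilize a direct sum of $[K':K]$ copies of the module.

We use the following known theorem, valid in every characteristic. It combines King's criterion [Ki] with the determinantal description of semi-invariants [DW, DZ]; see [AK, §6] for Kronecker modules.

**Theorem 2.3.** *Let $R\otimes W\to W'$ be a semistable Kronecker module over an algebraically closed field. For some $t\ge1$, there is a matrix with entries in $R$ that induces an isomorphism $W^{\oplus tw'}\to (W')^{\oplus tw}$.*

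By taking block diagonal matrices, the same then holds for every positive multiple of $t$.

## 3. Expansion in boxes

For a nonzero integer $a$, put
$$I(a)=\{0,\dots,a-1\}\ \text{ if } a>0,\qquad I(a)=\{a,\dots,-1\}\ \text{ if } a<0 .$$
For $a\in\mathbb Z^n$ with nonzero coordinates, put $I(a)=\prod_i I(a_i)$. Then $|I(a)|=\prod_i|a_i|$. We write $\mu(S)$ for the density of a subset $S$ in its box.

Let $0\le\gamma\le1$. A pair $(a,b)$ of such vectors is *$\gamma$-admissible* if $a_ib_i>0$ and $b_i-a_i\ge\gamma|b_i|$ for all $i$. For such a pair and $S\subset I(a)$, define
$$S^+=\{u+l:\ u\in S,\ l\in\mathbb Z^n,\ 0\le l_i\le b_i-a_i\ \text{for all } i\}\cap I(b).$$

**Lemma 3.1.** *If $(a,b)$ is $\gamma$-admissible and $\theta=\mu(S)$, then*
$$\mu(S^+)\ge\theta+\frac\gamma n\,\theta(1-\theta).$$

*Proof.* First let $n=1$. We may assume $S\neq\emptyset$.

If $a>0$, no sum $u+l$ leaves $I(b)$, so $|S^+|\ge|S|+b-a$. Hence
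$$\mu(S^+)\ge\theta+(1-\theta)\frac{b-a}{b}\ge\theta+\gamma(1-\theta).$$

If $a<0$, put $T=I(b)\setminus S^+$. The claim is clear when $T$ is empty. Otherwise $T-\{0,\dots,b-a\}$ is a subset of $I(a)\setminus S$ with at least $|T|+b-a$ elements. Since $|a|-|b|=b-a$, this gives $|S^+|\ge|S|$. Hence
$$\mu(S^+)\ge\theta\,|a|/|b|\ge\theta+\gamma\theta .$$

Now let $n$ be arbitrary. The set $S^+$ is obtained by applying the one-dimensional operation, line by line, in each coordinate direction. The directions can be taken in any order, and no step decreases the density.

For a line $\ell\subset I(a)$ in direction $i$, let $\theta_\ell$ be the density of $S\cap\ell$ in $\ell$. Let $e_i$ be the average of $\theta_\ell(1-\theta_\ell)$ over these lines. Starting with direction $i$ gives
$$\mu(S^+)\ge\theta+\gamma e_i .$$

It remains to show that $\sum_ie_i\ge\theta(1-\theta)$, which is a case of the Efron–Stein inequality. Choose $u,v\in I(a)$ independently and uniformly. Exactly one of them lies in $S$ with probability $2\theta(1-\theta)$. Pass from $u$ to $v$ by replacing one coordinate at a time. Membership in $S$ changes at the $i$-th step with probability $2e_i$. The union bound gives the inequality. ∎

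## 4. A semistability theorem

In this section $K$ is any field and $P=(\mathbb P^1_K)^n$, with affine coordinates $x_1,\dots,x_n$ and origin $0$. Fix a finite morphism
$$s:P\to\mathbb P^n_K\quad\text{with}\quad s^*\mathcal O(1)=\mathcal O(1,\dots,1),$$
and put $o=s(0)$.

Adding an integer to a vector means adding it to every coordinate. For $a\in\mathbb Z^n$ and a sheaf $F$ on $P$, write
$$F\langle a\rangle=F\otimes\mathcal O(a_1-1,\dots,a_n-1).$$
Let $q(a)$ be the number of negative coordinates of $a$. For a vector bundle $V$ on $\mathbb P^n_K$, put
$$W(V,a)=H^{q(a)}\big(P,(s^*V)\langle a\rangle\big).$$
If all $a_i$ are nonzero, Serre duality gives $W(V,a)^*=W(V^\vee,-a)$.

If some $a_i$ is zero, then $\mathcal O\langle a\rangle$ has no cohomology. Otherwise, by the Künneth formula, its only cohomology is $W(\mathcal O,a)$. This space has the Čech basis $\{x^u:u\in I(a)\}$.

We identify sections of $\mathcal O(b-a)$ with polynomials of degree at most $b_i-a_i$ in $x_i$. For a $0$-admissible pair $(a,b)$, the monomial $x^l$ acts from $W(\mathcal O,a)$ to $W(\mathcal O,b)$ by
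$$x^l\cdot x^u=\begin{cases}x^{u+l}&\text{if } u+l\in I(b),\\ 0&\text{otherwise.}\end{cases}\tag{4.1}$$

Let $c\ge1$ be an integer. Call $V$ *$c$-bounded* if $V$ and $V^\vee$ are both $c$-regular. In that case the module $\bigoplus_{t\ge c}H^0(V(t))$ has a linear resolution, of length at most $n$ because the module has positive depth. The same holds for $V^\vee$. Sheafifying both resolutions and dualizing the second gives exact sequences of vector bundles
$$0\to\mathcal O(-c-n)^{\beta_n}\to\cdots\to\mathcal O(-c)^{\beta_0}\to V\to0,\tag{4.2}$$
$$0\to V\xrightarrow{\ \iota\ }\mathcal O(c)^{\nu}\xrightarrow{\ \Psi\ }\mathcal O(c+1)^{\nu_1}\to\cdots\to\mathcal O(c+n)^{\nu_n}\to0.\tag{4.3}$$
The components of $\iota$ form a basis of $H^0(V^\vee(c))$. Both sequences are locally split, so they stay exact under pullback and on fibres.

**Lemma 4.1.** *Let $V$ be $c$-bounded of rank $d$. Put $e=c+n$, and suppose $|a_i|\ge e$ for all $i$. Then:*

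*(a) $(s^*V)\langle a\rangle$ has cohomology only in degree $q(a)$.*

*(b) $\iota$ induces an injection $W(V,a)\hookrightarrow W(\mathcal O,a+c)^\nu$.*

*(c) $d\prod_i(|a_i|-e)\le\dim W(V,a)\le d\prod_i(|a_i|+e)$.*

*Proof.* For $|t|\le e$, the bundle $\mathcal O\langle a+t\rangle$ has no cohomology outside degree $q(a)$. So (4.2) gives the vanishing in (a) above degree $q(a)$, and (4.3) gives it below degree $q(a)$. The latter argument also applies to $\operatorname{coker}\iota$, which proves (b).

For (c), the sequence (4.2) shows that
$$\chi(y):=\chi\big((s^*V)\langle y\rangle\big)=\sum_r(-1)^r\beta_r\prod_i(y_i-c-r).$$
This polynomial has degree at most one in each $y_i$, and the coefficient of $y_1\cdots y_n$ is $d$. Interpolation gives
$$\chi(y)=\sum_{\sigma\in\{\pm1\}^n}\lambda_\sigma\prod_i(y_i+\sigma_ie),\qquad \lambda_\sigma=\frac{(-1)^{q(\sigma)}\chi(e\sigma)}{(2e)^n}.$$
By (a), every $\lambda_\sigma$ is nonnegative. Comparing top coefficients gives $\sum_\sigma\lambda_\sigma=d$. Therefore
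$$\dim W(V,a)=(-1)^{q(a)}\chi(a)=\sum_\sigma\lambda_\sigma\prod_i|a_i+\sigma_ie|$$
lies between the stated bounds. ∎

A $K$-subspace $\Lambda\subset\operatorname{Hom}(V,V(c))$ is *transitive at $o$* if, for every nonzero vector $v$ in the fibre $V|_o$,
$$\{\phi(o)v:\phi\in\Lambda\}=V(c)|_o .$$
Equivalently, for every nonzero $v$ and every nonzero linear form $\lambda$ on $V(c)|_o$, some $\phi\in\Lambda$ has $\lambda(\phi(o)v)\ne0$. So transitivity is preserved by transposition. The condition concerns only vectors over $K$, and it need not persist over $\overline K$.

**Proposition 4.2.** *For $n\ge1$ and $0<\delta\le1$ there is a constant $C_1=C_1(n,\delta)$ with the following property.*

*Let $V\neq0$ be $c$-bounded, let $\Lambda\subset\operatorname{Hom}(V,V(c))$ be transitive at $o$, and let $m\ge C_1c$. Let $a,b\in\mathbb Z^n$ satisfy*
$$a_ib_i>0,\qquad \delta m\le|a_i|,|b_i|\le nm,\qquad b_i-a_i\ge\delta m\qquad\text{for all } i.\tag{4.4}$$
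*Let $R$ be the space of maps $(s^*V)\langle a\rangle\to(s^*V)\langle b\rangle$ spanned by*

- *the maps $z\cdot\mathrm{id}$ with $z\in H^0(\mathcal O(b-a))$, and*
- *the maps $z\cdot s^*\phi$ with $z\in H^0(\mathcal O(b-a-c))$ and $\phi\in\Lambda$.*

*Then the Kronecker module $R\otimes W(V,a)\to W(V,b)$ is semistable.*

*Proof.* Put $d=\operatorname{rk}V$, $\varepsilon=c/m$, $a'=a+c$ and $b'=b+c$. All implied constants in $O(\varepsilon)$ depend only on $n$ and $\delta$.

Take $C_1$ large enough that $\delta m>2(c+n)$. Then Lemma 4.1 applies to $a$ and $b$, and none of the shifts used below changes the sign of a coordinate. By Lemma 4.1(c),
$$\dim W(V,a)=(1+O(\varepsilon))\,d\,|I(a')|,\qquad \dim W(V,b)=(1+O(\varepsilon))\,d\,|I(b')|.\tag{4.5}$$

Suppose that $RU\subset U'$ and that
$$\theta:=\frac{\dim U}{\dim W(V,a)}\ >\ \theta':=\frac{\dim U'}{\dim W(V,b)} .$$

**Step 1: we may assume $\theta'\le1/2$.** The hypotheses are preserved if we replace $(V,a,b)$ by $(V^\vee,-b,-a)$ and $\Lambda$ by its transpose. By Serre duality this replaces the Kronecker module by its dual. The pair $((U')^\perp,U^\perp)$ destabilizes the dual, with relative dimensions $1-\theta'>1-\theta$. If $\theta'>1/2$, then $1-\theta<1/2$, and we pass to the dual.

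**Step 2: initial coefficients.** By Lemma 4.1(b) we may regard
$$U\subset\bigoplus_{u\in I(a')}K^\nu x^u,\qquad U'\subset\bigoplus_{u\in I(b')}K^\nu x^u .$$
Order $\mathbb Z^n$ lexicographically. Define
$$U_u=\Big\{w_u:\ w=\sum_v w_vx^v\in U,\ \ w_v=0\text{ for all }v<u\Big\}\subset K^\nu ,$$
and define $U'_u$ in the same way. These are the graded pieces of filtrations, so
$$\dim U=\sum_u\dim U_u,\qquad \dim U'=\sum_u\dim U'_u .$$

The lexicographic order is translation invariant. Hence (4.1) gives the following rule for any matrix $\Theta$ of polynomials.

> (∗) Suppose $w$ has no terms below $u$, and $u+l$ lies in the target box. Then $x^l\Theta w$ has no terms below $u+l$, and its coefficient at $u+l$ is $\Theta(0)w_u$.

Let $S=\{u\in I(a'):U_u\ne0\}$.

**Step 3: $\mu(S)\le3/4$.** Regard $\Psi$ as a matrix of polynomials by pulling it back to $P$. Let $F\subset K^\nu$ be the image of the fibre $V|_o$ under $\iota$. By (4.3), $F=\ker\Psi(0)$ and $\dim F=d$.

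Put $S_0=S\cap I(a'+c)$ and let $u\in S_0$. Since $c\ge1$, we have $I(a')\cap I(a'+c)\subset I(a'+1)$, so $u\in I(a'+1)$. Every $w\in U$ satisfies $\Psi w=0$. Rule (∗), with $\Theta=\Psi$ and $l=0$, therefore gives
$$0\ne U_u\subset F .$$

For each $\phi\in\Lambda$ there is a $\nu\times\nu$ matrix $\Phi$ of forms of degree $c$ with $\Phi\circ\iota=\iota(c)\circ\phi$. This holds because the map
$$H^0(V^\vee(c))\otimes H^0(\mathcal O(c))\to H^0(V^\vee(2c))$$
is surjective. Pull $\Phi$ back to $P$ as well. Then $\Phi(0)$ acts on $F$ as $\phi(o)$. Moreover $x^l\Phi\,U\subset U'$ whenever $0\le l_i\le b_i-a_i-c$ for all $i$.

By (∗) and transitivity, $U'_{u+l}\supset F$ for every such $l$ with $u+l\in I(b')$. So $\dim U'_v\ge d$ for all $v\in S_0^+$, where $S_0^+$ is formed for the $0$-admissible pair $(a'+c,b')$. Lemma 3.1 gives
$$\frac{|S_0|}{|I(a'+c)|}\le\frac{|S_0^+|}{|I(b')|}\le\frac{\dim U'}{d\,|I(b')|}\le\frac12+O(\varepsilon).$$
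We also have
$$|I(a'+c)|=(1+O(\varepsilon))\,|I(a')|,\qquad |I(a')\setminus I(a'+c)|=O(\varepsilon)\,|I(a')| .$$
Hence $\mu(S)\le\frac12+O(\varepsilon)$, which is at most $3/4$ when $C_1$ is large.

**Step 4: expansion.** The pair $(a',b')$ is $\gamma$-admissible with $\gamma=\delta/(2n)$. For $t\ge1$ put
$$S_t=\{u:\dim U_u\ge t\}\subset I(a'),\qquad S'_t=\{u:\dim U'_u\ge t\}\subset I(b').$$
Rule (∗) with $\Theta=\mathrm{id}$ shows that $S_t^+\subset S'_t$, where now $S_t^+$ is formed for $(a',b')$. Since $S_t\subset S$, Step 3 and Lemma 3.1 give
$$\mu(S'_t)\ge\Big(1+\frac{\gamma}{4n}\Big)\mu(S_t).$$
Summing over $t\ge1$ gives
$$\frac{\dim U'}{|I(b')|}\ge\Big(1+\frac{\gamma}{4n}\Big)\frac{\dim U}{|I(a')|}.$$
By (4.5),
$$\theta'\ge\Big(1+\frac\gamma{4n}\Big)(1+O(\varepsilon))\,\theta .$$
When $C_1$ is large, the right side is at least $\theta$. This contradicts $\theta>\theta'$. ∎

The constant $C_1$ does not depend on the rank of $V$. This is the source of the uniformity in Theorems A and C.

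## 5. Construction of Ulrich sheaves

All the main results follow from the next statement.

**Theorem 5.1.** *For each $n\ge1$ there is a positive integer $C(n)$ with the following property.*

*Let $X$ be an $n$-dimensional variety over a field $k$, with an MCM sheaf $M$, a polarization $H$ and a line bundle $N$. Let $c\ge1$ be an integer such that the sheaves*
$$\mathcal End(M),\qquad M\otimes N^{-j},\qquad M^D\otimes N^{j}\qquad(1\le j\le n)$$
*are $c$-regular for $H$. Let $m\ge C(n)c$, and suppose that $L=H^m\otimes N$ is a polarization.*

*Then $(X,L)$ carries an Ulrich sheaf. If $M$ is locally free, it carries an Ulrich bundle.*

*Proof.* We impose finitely many lower bounds on $C(n)$, each depending only on $n$.

**Step 1: a linear system with a positive solution.** For $\xi\in[0,1]^n$ and $1\le j\le n$, put
$$\operatorname{vol}_j(\xi)=\prod_{i=1}^n|i-j+\xi_i| .$$
Let $\xi^0=(\frac12,\dots,\frac12)$. For $1\le\alpha\le n$, let $\xi^\alpha$ have $\alpha$-th coordinate $\frac14$ and all other coordinates equal to $\delta$. Consider the following system in the unknowns $r_1,\dots,r_n$:
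$$\sum_{\alpha=1}^n\operatorname{vol}_j(\xi^\alpha)\,r_\alpha=\operatorname{vol}_j(\xi^0)\qquad(1\le j\le n).\tag{5.1}$$

For $\delta=0$ its matrix is diagonal with positive diagonal entries, and its right side is positive. We can therefore fix $\delta=\delta(n)\in(0,\frac18]$ such that the matrix is invertible and all coordinates of the solution are positive. The same then holds for every system sufficiently close to (5.1).

**Step 2: a cover centred at the generic point.** If $k$ is finite, replace it by a rational function field over $k$. This preserves the hypotheses, and it is harmless by Lemma 2.2(b).

Choose a finite map $\pi:X\to\mathbb P^n$ with $\pi^*\mathcal O(1)=H$. The sheaves
$$V_j=\pi_*(M\otimes N^{-j})\qquad(0\le j\le n)$$
are vector bundles of the same rank $d>0$. By the hypotheses and (2.1), the bundles $V_1,\dots,V_n$ are $c$-bounded.

Let $K=k(\mathbb P^n)$, and let $o\in\mathbb P^n(K)$ be the rational point given by the generic point of $\mathbb P^n_k$. We extend scalars to $K$, keeping the names of the sheaves and of $\pi$. The space $\operatorname{Hom}_X(M,M\otimes H^c)\otimes_kK$ maps to $\operatorname{Hom}(V_j,V_j(c))$. Let $\Lambda_j$ be its image.

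*We claim that $\Lambda_j$ is transitive at $o$.* Let $\eta$ be the generic point of the original $k$-variety $X$, and trivialize all line bundles generically. The fibre $V_j|_o$ is then $M_\eta$, viewed as a vector space over the subfield $K\subset k(X)$.

The sheaf $(\pi_*\mathcal End(M))(c)$ is globally generated, by regularity. So the values at $o$ of the elements of $\Lambda_j$ fill out its generic stalk, which is $\operatorname{End}_{k(X)}(M_\eta)$. Since $k(X)$ is a field, this algebra can send any nonzero vector of $M_\eta$ to any vector. This proves the claim.

Multiplication of binary linear forms gives a finite flat map $P=(\mathbb P^1_K)^n\to\mathbb P^n_K$ that pulls $\mathcal O(1)$ back to $\mathcal O(1,\dots,1)$. Compose it with an element of $\mathrm{PGL}_{n+1}(K)$ to obtain a map $s$ with $s(0)=o$. Put
$$Y=X_K\times_{\mathbb P^n_K}P .$$
The projection $\tau:Y\to X_K$ is finite, flat and surjective. The projection $g:Y\to P$ is finite. Write $L_Y=\tau^*L$.

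**Step 3: the building blocks.** For $0\le\alpha\le n$, define $a^\alpha\in\mathbb Z^n$ and a sheaf $A_\alpha$ on $Y$ by
$$a^\alpha_i=im+\lceil m\xi^\alpha_i\rceil,\qquad A_\alpha=\tau^*M\otimes g^*\mathcal O\langle a^\alpha\rangle .$$
Base change and the projection formula give
$$g_*(A_\alpha\otimes L_Y^{-j})=(s^*V_j)\langle a^\alpha-jm\rangle\qquad(0\le j\le n).\tag{5.2}$$

For $m\ge8$ we have
$$\delta m\le\lceil m\xi_i^\alpha\rceil\le(1-\delta)m\quad(\alpha\ge0),\qquad a^0_i-a^\alpha_i\ge\tfrac m4-1\ge\delta m\quad(\alpha\ge1).$$
Let $1\le j\le n$. The $i$-th coordinate of $a^\alpha-jm$ is negative exactly when $i<j$. For $\alpha\ge1$, the pair $(a^\alpha-jm,\ a^0-jm)$ satisfies (4.4).

Take $C(n)$ large enough that $\delta m>c+n$. By Lemma 4.1, the only cohomology of $A_\alpha\otimes L_Y^{-j}$ is
$$W_{j\alpha}:=H^{j-1}(Y,A_\alpha\otimes L_Y^{-j})=W(V_j,a^\alpha-jm).$$
Its dimension $h_{j\alpha}$ is positive and satisfies
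$$\frac{h_{j\alpha}}{d\,m^n}=\operatorname{vol}_j(\xi^\alpha)+O(c/m),$$
with an implied constant depending only on $n$. By Step 1, if $C(n)$ is large, there are positive rational numbers $r_1,\dots,r_n$ with
$$\sum_{\alpha=1}^nr_\alpha h_{j\alpha}=h_{j0}\qquad(1\le j\le n).\tag{5.3}$$

Take also $C(n)\ge C_1(n,\delta)$, and apply Proposition 4.2 to $V_j$, $\Lambda_j$ and the pair $(a^\alpha-jm,\ a^0-jm)$. The maps spanning the space $R$ of that proposition are built from sections of line bundles on $P$ and from maps $M\to M\otimes H^c$. Under (5.2), they are therefore induced by homomorphisms $A_\alpha\to A_0$ on $Y$.

Enlarging the space of operators preserves semistability. Hence, for all $1\le j,\alpha\le n$, the Kronecker module
$$\operatorname{Hom}_Y(A_\alpha,A_0)\otimes W_{j\alpha}\longrightarrow W_{j0}\tag{5.4}$$
is semistable.

We now extend scalars to $\Omega=\overline K$, again keeping the notation. By §2, the modules (5.4) remain semistable.

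**Step 4: one twist at a time.** Choose a positive integer $T$ so divisible that every number
$$t_{j\alpha}=Tr_\alpha/h_{j0}\qquad(1\le j,\alpha\le n)$$
is an integer for which the conclusion of Theorem 2.3 holds for (5.4). Put
$$A=\bigoplus_{\alpha=1}^nA_\alpha^{\oplus Tr_\alpha},\qquad B=A_0^{\oplus T}.$$

Fix $j\in\{1,\dots,n\}$. For each $\alpha\ge1$, Theorem 2.3 gives a homomorphism
$$A_\alpha^{\oplus Tr_\alpha}=A_\alpha^{\oplus t_{j\alpha}h_{j0}}\longrightarrow A_0^{\oplus t_{j\alpha}h_{j\alpha}}$$
that induces an isomorphism on $H^*(Y,-\otimes L_Y^{-j})$. By (5.3), we have $\sum_\alpha t_{j\alpha}h_{j\alpha}=T$. So the direct sum of these homomorphisms is a map $A\to B$ that induces an isomorphism on $H^*(Y,-\otimes L_Y^{-j})$.

Thus, for each $j$, the maps with this property form a nonempty Zariski open subset of the vector space $\operatorname{Hom}_Y(A,B)$. Choose $\varphi:A\to B$ in the intersection of these $n$ open subsets.

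**Step 5: the kernel of $\varphi$ is Ulrich.** Choose a finite map $\rho:Y\to\mathbb P^n_\Omega$ with $\rho^*\mathcal O(1)=L_Y$. By the choice of $\varphi$, Lemma 2.1 applies to the complex $[\rho_*A\to\rho_*B]$. Since $\rho_*$ is exact, both $\rho_*\ker\varphi$ and $\rho_*\operatorname{coker}\varphi$ are trivial bundles. So each of $\ker\varphi$ and $\operatorname{coker}\varphi$ is either zero or Ulrich for $L_Y$.

*The cokernel is zero.* By (5.2),
$$g_*(A_0\otimes L_Y^{-1})=s^*(V_1(c))\otimes\mathcal O(a^0-m-c-1).$$
Every coordinate of $a^0-m-c-1$ is at least $m/2-c-1\ge0$, so this sheaf is globally generated. Since $g$ is finite, $A_0\otimes L_Y^{-1}$ is globally generated too. Hence $(\operatorname{coker}\varphi)\otimes L_Y^{-1}$ is globally generated. It has no nonzero sections, so it is zero.

*The kernel is nonzero.* Otherwise $\varphi$ would be an isomorphism, and so $g_*A\cong g_*B$. Restrict these bundles to a line $\mathbb P^1\times\{\mathrm{pt}\}\subset P$, and let $\kappa$ be the slope of $s^*V_0$ on this line. By (5.2), the slope of $g_*A_\alpha$ there is $\kappa+a_1^\alpha-1$. Since $a^\alpha_1<a^0_1$ for all $\alpha\ge1$, the slope of $g_*A$ is smaller than that of $g_*B$. This is a contradiction.

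So $E=\ker\varphi$ is Ulrich for $L_Y$, and the sequence $0\to E\to A\to B\to0$ is exact. By Lemma 2.2(a), $\tau_*E$ is an Ulrich sheaf on $(X_\Omega,L)$.

If $M$ is locally free, so are $A$, $B$ and $E$. Then $\tau_*E$ is locally free, because $\tau$ is finite and flat. Lemma 2.2(b) completes the proof. ∎

## 6. Proofs of the main theorems

### Proof of Theorem A

Let $M$ be an MCM sheaf on $X$, with $M=\mathcal O_X$ if $X$ is Cohen–Macaulay. Put $c=n+1$ and $m=C(n)c$.

The group $\operatorname{Num}(X)$ of line bundles modulo numerical equivalence is finitely generated. Choose line bundles $N_1,\dots,N_r$ representing all classes of $\operatorname{Num}(X)/m\operatorname{Num}(X)$. Fix a very ample line bundle $G$.

We use Fujita's vanishing theorem, which holds over any field [Fu, Ke]. It states that for each coherent sheaf $F$ and all large $e$,
$$H^i(F\otimes G^e\otimes Q)=0\qquad\text{for all } i>0\text{ and all nef line bundles } Q .$$
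Choose one $e$ that works for the finitely many sheaves
$$\mathcal O_X,\qquad\mathcal End(M),\qquad M\otimes N_t^{-j},\qquad M^D\otimes N_t^{j}\qquad(1\le t\le r,\ 1\le j\le n).$$

Put $H_0=G^{e+n+1}$. If $H\otimes H_0^{-1}$ is nef, then $H\otimes G^{-1}$ is $0$-regular for $G$. It is therefore globally generated, and $H$ is very ample.

Choose $L_0$ such that $L_0\otimes H_0^{-1}$ and all the bundles $L_0\otimes N_t^{-1}\otimes H_0^{-m}$ are nef. Let $L\otimes L_0^{-1}$ be nef. Then $L$ is very ample.

Write $L=H^m\otimes N$, with $N$ numerically equivalent to some $N_t$. The bundle $(H\otimes H_0^{-1})^m$ is numerically equivalent to
$$(L\otimes L_0^{-1})\otimes(L_0\otimes N_t^{-1}\otimes H_0^{-m}),$$
so it is nef. Hence $H\otimes H_0^{-1}$ is nef and $H$ is very ample.

For $1\le i\le n$ we have $c-i\ge1$, so $H^{c-i}\otimes G^{-e}$ is nef. It remains nef after tensoring with any power of the numerically trivial bundle $N\otimes N_t^{-1}$. By the choice of $e$, all the regularity hypotheses of Theorem 5.1 hold. That theorem gives an Ulrich sheaf for $L$, which is a bundle when $M=\mathcal O_X$. ∎

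### Proof of Theorem B

An Ulrich sheaf is MCM, so the condition is necessary.

Conversely, suppose that $X$ has an MCM sheaf. By Theorem A, there is an Ulrich sheaf for $L^{p^e}$ when $e$ is large. Let $E$ be its base change to $X_{\bar k}$.

The absolute Frobenius $\mathrm{Fr}$ of $X_{\bar k}$ is finite, and $(\mathrm{Fr}^e)^*L\cong L^{p^e}$. By Lemma 2.2(a), the sheaf $\mathrm{Fr}^e_*E$ is Ulrich for $L$ on $X_{\bar k}$. By Lemma 2.2(b), $(X,L)$ has an Ulrich sheaf. If $X$ is smooth, this sheaf is locally free. ∎

### Proof of Theorem C

By Kodaira vanishing, $\mathcal O_X$ and $\omega_X$ are $(n+t)$-regular for $H$. Apply Theorem 5.1 with $M=N=\mathcal O_X$ and $c=n+t$. Since $n+t\le(n+1)t$, we can take $C'(n)=(n+1)C(n)$. ∎

**Remark 6.1.** An Ulrich bundle on a smooth complex surface with very ample $L$ forces $(L\cdot L)\ge\sigma$, where $\sigma$ is the signature [An1, Proposition 2.1]. For each $\ell\ge6$, Anghel's complete quadrangle surface has a polarization $H$ with
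$$\omega\cong H^{\ell-2},\qquad(H\cdot H)=5\ell^3,\qquad\sigma=\ell^3(\ell^2-10)/3;$$
see [An2, §§4–5]. Theorem C applies with $t=\ell-1$, while an Ulrich bundle for $H^m$ requires $15m^2\ge\ell^2-10$. So the bound in Theorem C cannot be made sublinear in $t$.

### Proof of Theorem D

We prove a more general statement.

*Suppose that $X$ has an MCM sheaf, an endomorphism $f$, and an ample divisor $D$ with $f^*D-D$ ample. Then $X$ has an Ulrich sheaf for every polarization $L$.*

The map $f$ is finite, because $f^*D$ is ample. In additive notation, choose a rational $\epsilon>0$ such that $f^*D-(1+\epsilon)D$ and $L-\epsilon D$ are nef. Pullback preserves nefness, so by induction
$$(f^t)^*L-\epsilon(1+\epsilon)^tD$$
is nef for every $t\ge0$. Hence $(f^t)^*L-L_0$ is nef for large $t$, where $L_0$ is as in Theorem A. That theorem gives an Ulrich sheaf $E$ for $(f^t)^*L$. By Lemma 2.2(a), $(f^t)_*E$ is Ulrich for $L$.

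On an abelian variety, take $f$ to be multiplication by $2$, so that $f^*D\equiv4D$. A normal toric variety is Cohen–Macaulay [Ho], and multiplication by $2$ on its lattice gives an endomorphism with $f^*D\equiv2D$. In the smooth cases the resulting Ulrich sheaves are locally free. ∎
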